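# The Yamabe constant of S²×ℝ²

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Yamabe minimizer on S²×ℝ² is constant on the sphere factor. Hence Y(S²×ℝ²) = 4√(6π)‖Q‖₂ ≈ 59.405, where Q is the ground state of the planar cubic Schrödinger equation. This answers a question of Akutagawa, Florit and Petean when both factors are two-dimensional. It follows that S²×S² has larger Yamabe invariant than ℂP². We also improve the four-dimensional surgery constant enough to compute new Yamabe invariants exactly. Finally, we show that the general question has a negative answer whenever the compact factor has dimension at least three.

## 1. Introduction

For a Riemannian manifold (X,g) of dimension N ≥ 3, put a_N = 4(N−1)/(N−2) and

$$Y(X,g)=\inf_{0\ne u\in C_c^\infty(X)}\frac{\int (a_N|\nabla u|^2+s_gu^2)}{\|u\|_{2N/(N-2)}^2}.$$

The Yamabe invariant of a closed manifold is σ(X) = sup_g Y(X,g). For reference, σ(S⁴) = 8√6π ≈ 61.562 and σ(ℂP²) = 12√2π ≈ 53.315 (see [GL]).

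Let (Mᵐ,g) be closed with constant positive scalar curvature. Akutagawa, Florit and Petean [AFP] showed that Y(M×ℝⁿ) is the limit of the Yamabe constants of products of M with a very large closed n-manifold. Write Y_{ℝⁿ}(M×ℝⁿ) for the infimum over functions of the Euclidean variable alone.

**Question [AFP].** Is Y(M×ℝⁿ) = Y_{ℝⁿ}(M×ℝⁿ) when g is a Yamabe metric?

### Previous results

For the unit round sphere S², the best results I know are the following.

- Y(S²×ℝ²) ≤ Y_{ℝ²}(S²×ℝ²) ≈ 59.405 ≈ 0.965 σ(S⁴) [AFP]. The linear stability of this candidate was studied by Petean and Ruiz [PR2].
- Y(S²×ℝ²) ≥ 0.68 σ(S⁴) [PR1]. Ruiz and Vázquez Juárez [RV] raised the factor to about 0.78.
- σ(S²×S²) > 16π ≈ 50.265, by Böhm, Wang and Ziller [BWZ].
- If X′ is obtained from a closed 4-manifold X by surgery on a circle, then σ(X′) ≥ min{σ(X), Λ₄,₁}, where Λ₄,₁ is the constant of Ammann, Dahl and Humbert [ADH1]. The known bounds are Λ₄,₁ ≥ 38.9 [ADH2] and Λ₄,₁ ≥ 43.9 [RV].

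### New results

Let Q be the unique positive radial H¹ solution of −ΔQ+Q = Q³ on ℝ² [Kw], and set

$$\mu=4\sqrt{6\pi}\,\|Q\|_{L^2(\mathbb R^2)}\approx 59.405 .$$

The decimal value, taken from [AFP], is not used in any proof. We prove the bound μ ≥ 18π, which suffices for all comparisons with σ(ℂP²).

**Theorem 1.** Y(S²×ℝ²) = Y_{ℝ²}(S²×ℝ²) = μ. The minimizers in H¹ are exactly the functions cQ((z−z₀)/√3), with c ≠ 0 and z₀ ∈ ℝ².

Lifting to the double cover gives Y(ℝP²×ℝ²) = Y_{ℝ²}(ℝP²×ℝ²) = μ/√2. So the Question has a positive answer for m = n = 2.

**Corollary 2.** Every S²-bundle X over a closed surface has σ(X) ≥ μ > σ(ℂP²). This includes S²×S² and $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$.

**Corollary 3.** Λ₄,₁ ≥ (2√2/3)μ ≈ 56.007. In particular, Λ₄,₁ ≥ σ(ℂP²).

**Corollary 4.** Suppose a group Γ has a finite presentation with k relators whose exponent-sum matrix has rank k. Then there is a closed oriented 4-manifold with fundamental group Γ and Yamabe invariant exactly 12√2π.

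Examples of such groups are all cyclic groups and all knot groups.

**Theorem 5.** For all m ≥ 3 and n ≥ 1, there is a Yamabe metric g of positive scalar curvature on Sᵐ with Y((Sᵐ,g)×ℝⁿ) < Y_{ℝⁿ}((Sᵐ,g)×ℝⁿ).

The metrics in Theorem 5 are far from round. We do not settle the case of round Sᵐ×ℝⁿ with m,n ≥ 2 and m+n ≥ 5.

### Method

Felli and Schneider [FS] located symmetry breaking in the Caffarelli–Kohn–Nirenberg inequalities by linearizing on a cylinder and expanding in spherical harmonics. The threshold occurs when the first harmonic sector acquires a zero mode, which they could compute explicitly.

Here no solution is explicit, and linear stability would not be enough. We therefore apply their idea to a hypothetical nonsymmetric minimizer. After symmetrization, its angular derivative is a positive zero mode of the linearization in the first harmonic sector.

We use this zero mode as a probability measure. One test function shows that a certain nonnegative quantity has mean exactly 1/48. The zero-mode equation also forces the measure to spread out in ℝ², and this makes the same mean larger than 1/48.

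The tensor B below is of the kind used in the rigidity arguments of Obata, Gidas–Spruck, and Dolbeault–Esteban–Loss [DEL].

## 2. Reduction to a rigidity statement

Let X = S²×ℝ². The Yamabe quotient is ∫(6|∇u|²+2u²)/‖u‖₄². We write z ∈ ℝ², r = |z|, θ for the polar angle on S², and x = cos θ. Our sign convention is Δ = div ∇.

**Existence.** We have Y(X) < σ(S⁴) by [AFP, Theorem 1.3]. Take a nonnegative minimizing sequence with ‖u_j‖₄ = 1.

Suppose u_j → 0 in L³. Then v_j = (u_j−1)₊ satisfies ‖v_j‖₂ → 0 and ‖v_j‖₄ → 1. Aubin's inequality on manifolds of bounded geometry [Au, Theorem 2.21],

$$(\sigma(S^4)-\varepsilon)\|v\|_4^2\le 6\|\nabla v\|_2^2+C_\varepsilon\|v\|_2^2,$$

then gives Y(X) ≥ σ(S⁴), a contradiction. So by Lions's vanishing lemma, translates of a subsequence have a nonzero weak limit. By the Brezis–Lieb lemma, this limit is a minimizer.

**Regularity and decay.** By standard regularity theory, every minimizer is a constant multiple of a smooth positive solution of

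$$-\Delta u+\tfrac13u=2u^3 \tag{1}$$

that tends to zero at infinity. Comparison with e^{−r/2} gives u ≤ Ce^{−r/2}. Harnack's inequality and interior estimates give

$$|\nabla^ku|\le C_ku\qquad(k\ge1). \tag{2}$$

**Symmetrization.** Given a positive minimizer u, let u^♯ be its symmetric decreasing rearrangement in z on each slice. Let u* be the spherical cap rearrangement of u^♯ on each slice S²×{z}.

Both operations preserve Lᵖ norms, and neither increases ∫|∇_z u|² or ∫|∇_{S²}u|². This follows from the Pólya–Szegő inequality and the L² contraction property of rearrangement; see [Ba] and the proof of [ADH2, Lemma 2.1]. Hence u^♯ and u* are minimizers, and u* = u*(r,x) is nondecreasing in x.

**Proposition 6.** Let u = u(r,x) be a positive H¹ solution of (1) with u_x ≥ 0. Then u_x ≡ 0.

*Proof of Theorem 1, assuming Proposition 6.* The function u* is constant on each sphere, so by equimeasurability u^♯ is too. Since u and u^♯ are minimizers with the same Lᵖ norms,

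$$\int|\nabla u|^2=\int|\nabla u^\sharp|^2=\int|\nabla_zu^\sharp|^2\le\int|\nabla_zu|^2 .$$

Thus u depends only on z. By the Gidas–Ni–Nirenberg symmetry theorem and [Kw], it is a multiple of a translate of Q(z/√3).

Optimizing over dilations gives

$$Y(X)=8\sqrt{3\pi}\ \inf_{f\in H^1(\mathbb R^2)}\frac{\|\nabla f\|_2\|f\|_2}{\|f\|_4^2}. \tag{3}$$

The infimum equals ‖Q‖₂/√2 by [We], so Y(X) = μ. ∎

## 3. Proof of Proposition 6

Suppose that Ω := u_x is not identically zero. Put w = −log u.

A smooth axisymmetric function on S² is a smooth function of x ∈ [−1,1], and its k-th x-derivative is controlled by its first 2k derivatives on the sphere. So by (2), all (z,x)-derivatives of w of positive order are bounded, and those of u decay exponentially. This justifies the integrations by parts below.

### Step 1. The zero mode

On functions of (z,x) we have Δ = Δ_z+(1−x²)∂ₓ²−2x∂ₓ. Define

$$D=\Delta+2\cot\theta\,\partial_\theta=\Delta_z+(1-x^2)\partial_x^2-4x\partial_x,\qquad \mathcal A=D+6u^2-\tfrac73 .$$

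The operator D is the Laplacian of S⁴×ℝ² on axisymmetric functions. In particular it is symmetric for the measure sin³θ dθ dz. It also satisfies

$$\partial_x\Delta=(D-2)\partial_x. \tag{4}$$

Differentiating (1) therefore gives 𝒜Ω = 0. By the strong maximum principle, Ω > 0.

Let ⟨·⟩ denote the mean for the probability measure proportional to Ω sin³θ dθ dz. Let ⟨·⟩_z denote the conditional mean at fixed z. For every smooth φ(z,x) that is bounded together with its derivatives,

$$\langle\mathcal A\varphi\rangle=0. \tag{5}$$

### Step 2. Two facts on each sphere

Set

$$\tau=w_\theta\cot\theta=-xw_x,\qquad \Theta=2w_{\theta\theta}-w_\theta^2+2\tau,\qquad V=w_\theta^2-w_{\theta\theta}+\tau .$$

**Lemma 7.** We have ⟨Θ⟩_z = 0 for every z, and V ≥ 0 everywhere.

*Proof.* Since Ω sin θ = u w_θ,

$$\Theta\,\Omega\sin^3\theta=\partial_\theta\big(u\,w_\theta^2\sin^2\theta\big).$$

Integrating in θ proves the first claim.

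For the second, put f₁ = u_x sin θ and f₂ = u_{xx} sin²θ. Then f₂ = u_{θθ} − u_θ cot θ = uV. Let 𝓛 = −Δ+1/3−6u². Differentiating (1) once and twice in x gives

$$\Big(\mathcal L+\frac1{\sin^2\theta}\Big)f_1=0,\qquad \Big(\mathcal L+\frac4{\sin^2\theta}\Big)f_2=12uf_1^2\ge0 .$$

Because f₁ > 0 for 0 < θ < π, every Lipschitz ψ with compact support in that region satisfies

$$\int_X|\nabla\psi|^2+\Big(\tfrac13-6u^2+\frac1{\sin^2\theta}\Big)\psi^2=\int_Xf_1^2\,|\nabla(\psi/f_1)|^2\ge0 .$$

By cutting off, the left side is also nonnegative for ψ = max(−f₂,0). Indeed, this function is Lipschitz, is O(sin²θ), and decays exponentially together with its gradient. Testing the equation for f₂ with this ψ now gives 3∫ψ²/sin²θ ≤ 0. Hence f₂ ≥ 0. ∎

### Step 3. An exact identity

All gradients and Hessians are taken on X, with its product metric g. Put

$$E=u^2,\qquad G=|\nabla w|^2,\qquad h=\tfrac12(G+E),$$

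$$H=\nabla^2w+dw\otimes dw,\qquad B=H-hg .$$

Equation (1) becomes

$$\Delta w=G+2E-\tfrac13, \tag{6}$$

so tr B = −1/3.

Away from the axes, use the orthonormal frame in which e₁ = ∂_r, e₂ is the angular direction of ℝ², e₃ = ∂_θ, and e₄ is the azimuthal direction of S². The diagonal entries b_i = B(e_i,e_i) satisfy

$$b_2=\frac{w_r}{r}-h,\qquad b_3=w_{\theta\theta}+w_\theta^2-h,\qquad b_4=\tau-h. \tag{7}$$

In this frame define

$$B_*=\tfrac1{24}\,\mathrm{diag}(7,7,-9,-13).$$

Its trace is also −1/3.

**Lemma 8.** The function φ = 2τ−G+E+2/3 satisfies

$$\mathcal A\varphi+\tfrac23\Theta=\tfrac1{24}-2|B-B_*|^2 .$$

*Proof.* We have Ric(∇w,∇w) = w_θ² and ∇E = −2E∇w. Bochner's formula and (6) give

$$\Delta G=2|\nabla^2w|^2+4\nabla^2w(\nabla w,\nabla w)-8EG+2w_\theta^2=2|H|^2-2G^2-8EG+2w_\theta^2,$$

$$\Delta E=2EG-4E^2+\tfrac23E .$$

Using (4), Dx = −4x and (1−x²)w_{xx} = w_{θθ}−τ, we obtain

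$$D\tau=\cot\theta\,\partial_\theta(G+2E)-2w_{\theta\theta}.$$

In Dφ the terms containing ∂_θG cancel, which leaves

$$D\varphi=-12E\tau-4w_{\theta\theta}-\Delta G+\Delta E .$$

Adding (6E−7/3)φ gives

$$\mathcal A\varphi=-2|H|^2+8h^2+\tfrac{14}3(h-\tau)-4w_{\theta\theta}-2w_\theta^2-\tfrac{14}9 .$$

Now |H|² = |B|² − (2/3)h + 4h². Together with (7), this yields

$$\mathcal A\varphi+\tfrac23\Theta=-2|B|^2-\tfrac83b_3-\tfrac{10}3b_4-\tfrac{14}9 .$$

On the other hand, tr B = −1/3 and 2|B_*|² = 29/24, so

$$-2|B-B_*|^2=-2|B|^2-\tfrac83b_3-\tfrac{10}3b_4-\tfrac7{18}-\tfrac{29}{24}.$$

The lemma follows because 7/18 + 29/24 − 14/9 = 1/24. ∎

Taking means and using (5) and Lemma 7, we get

$$\big\langle|B-B_*|^2\big\rangle=\tfrac1{48}. \tag{8}$$

### Step 4. A lower bound on each sphere

Consider the linear functional ℓ(B) = b₂ + b₃/10 − b₄/2. By (7),

$$\ell(B)=\frac{w_r}r-\frac3{10}w_r^2-\frac3{10}E-\frac1{10}\Theta-\frac3{10}V .$$

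Since w_r/r − (3/10)w_r² ≤ 5/(6r²), Lemma 7 gives

$$\langle\ell(B)\rangle_z\le\frac5{6r^2}.$$

Also ℓ(B_*) = 21/40. On trace-free tensors, the squared norm of ℓ is

$$1+\tfrac1{100}+\tfrac14-\tfrac14\big(\tfrac35\big)^2=\tfrac{117}{100}.$$

Since B−B_* is trace-free, the Cauchy–Schwarz inequality gives

$$\big\langle|B-B_*|^2\big\rangle_z\ \ge\ \frac{100}{117}\Big(\frac{21}{40}-\frac5{6r^2}\Big)_+^2=\frac{49}{208}\,P(z), \tag{9}$$

where

$$P(z)=\Big(1-\frac{100}{63\,r^2}\Big)_+^2 .$$

### Step 5. The zero mode spreads out

Let ω(z) be the marginal density of our probability measure. Integrating 𝒜Ω = 0 against sin³θ dθ gives

$$\big(-\Delta_z+\tfrac73\big)\omega=6\langle u^2\rangle_z\,\omega\ge0 .$$

Hence ω = 𝒢∗ν for some probability density ν, where

$$\mathcal G(z)=\frac{7}{6\pi}K_0\big(\sqrt{7/3}\,|z|\big)$$

is the Green function of −Δ_z+7/3, normalized to have integral one.

Both 𝒢 and 1−P are nonnegative, radial and nonincreasing. By the Hardy–Littlewood rearrangement inequality, ∫P(z)𝒢(z−z₀)dz is therefore smallest at z₀ = 0. Substituting s = 7r²/12 gives

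$$\langle P\rangle\ge\int_{\mathbb R^2} P\,\mathcal G=I:=\int_0^\infty\Big(1-\frac ys\Big)_+^2\,2K_0(2\sqrt s)\,ds,\qquad y=\frac{25}{27}. \tag{10}$$

**Lemma 9.** I > 9/100.

*Proof.* We use the classical formulas

$$\int_0^\infty s^\zeta\,2K_0(2\sqrt s)\,ds=\Gamma(1+\zeta)^2,\qquad \Big(1-\frac1t\Big)_+^2=\frac1{2\pi i}\int_{\operatorname{Re}\zeta=1}\frac{2\,t^\zeta\,d\zeta}{\zeta(\zeta+1)(\zeta+2)} .$$

They give

$$I=\frac1{2\pi i}\int_{\operatorname{Re}\zeta=1}\frac{2\,\Gamma(1+\zeta)^2\,y^{-\zeta}}{\zeta(\zeta+1)(\zeta+2)}\,d\zeta .$$

Move the contour to the left. The integrals over Re ζ = −k−½ tend to zero by the factorial decay of Γ. There is a simple pole at 0, there are triple poles at −1 and −2, and there are double poles at −3, −4, ….

Let L = log y + 2γ = 1.077470…, where γ is Euler's constant, and let H_k = 1+½+…+1/k. Summing the residues gives

$$I=1-y\Big(L^2+\frac{\pi^2}3+2\Big)+y^2\Big(\frac12\Big(\frac72-L\Big)^2+\frac{\pi^2}6+\frac{13}8\Big)-\sum_{k\ge2}c_k,$$

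$$c_k=\frac{2y^{k+1}}{(k!)^2(k^3-k)}\Big(2H_k+\frac1{k-1}+\frac1k+\frac1{k+1}-L\Big).$$

The second and third terms of I are −5.97297… and 5.31915…. Moreover c₂ < 0.2485 and c₃ < 0.0063. For k ≥ 4 the last bracket is less than 2k, so

$$\sum_{k\ge4}c_k<\sum_{k\ge4}\frac4{(k!)^2(k^2-1)}<0.0005 .$$

Therefore

$$I>1-5.9730+5.3191-0.2485-0.0063-0.0005=0.0908. \qquad ∎$$

Combining (8), (9), (10) and Lemma 9, we find

$$\frac1{48}\ \ge\ \frac{49}{208}\,I\ >\ \frac{441}{20800}.$$

This is false, because 48·441 = 21168 > 20800. Proposition 6 and Theorem 1 follow. ∎

## 4. Proofs of the corollaries

### The bound μ ≥ 18π

The following argument is classical and is due to Nasibov. With the Fourier kernel e^{−2πiz·ξ}, the sharp Hausdorff–Young inequality [Be] on ℝ² reads $\|f\|_4^4\le\frac{16}{27}\|\hat f\|_{4/3}^4$. For κ > 0, Hölder's inequality gives

$$\|\hat f\|_{4/3}^4\le\big(\kappa^2\|f\|_2^2+\|\nabla f\|_2^2\big)^2\int_{\mathbb R^2}\frac{d\xi}{(\kappa^2+4\pi^2|\xi|^2)^2}.$$

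The last integral equals 1/(4πκ²). Optimizing over κ yields

$$\|f\|_4^4\le\frac{16}{27\pi}\|f\|_2^2\|\nabla f\|_2^2 .$$

By (3), μ ≥ 18π > 12√2π.

### Proof of Corollary 2

For products this follows from [AFP, Theorem 1.1]. Their localization argument also works for bundles, as follows.

By Smale's theorem the structure group reduces to O(3). Choose a connection and a metric on the base. Let g_t be the connection metric with unit round fibres and with the base metric multiplied by t². Its scalar curvature is 2+O(t⁻²).

Given ε > 0, cover the base by finitely many small trivializing discs. In coordinates dilated by t, the connection coefficients are O(1/t). So for large t, the metric g_t over each disc is (1+ε)-bilipschitz to an open subset of S²×ℝ².

Choose subordinate functions χ_i on the base with Σχ_i² = 1. Then |∇χ_i| = O(1/t), and Theorem 1 gives

$$\mu\|u\|_4^2\le\mu\sum_i\|\chi_iu\|_4^2\le(1+C\varepsilon)\int 6|\nabla u|^2+\big(2+O(t^{-2})\big)u^2 .$$

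Hence liminf_{t→∞} Y(X,g_t) ≥ μ. ∎

### Proof of Corollary 3

Let ℍ²_c be the simply connected surface of curvature −c², and let μ_c = Y(S²×ℍ²_c). We use three facts from [ADH2, §§2–3]:

- Λ₄,₁ ≥ inf_{0≤c≤1} μ_c.
- μ₁ = σ(S⁴).
- μ_c can be computed with functions that are radial on ℍ²_c.

The case c = 0 is Theorem 1, so let 0 < c ≤ 1. Take a compactly supported u, radial on ℍ²_c, with ‖u‖₄ = 1. Put

$$T=\int 6|\nabla_{S^2}u|^2+2u^2,\qquad R=\int6|\nabla_{\mathbb H}u|^2-2c^2u^2 .$$

The Yamabe quotient of u is R+T. We bound R in two ways and interpolate, refining the method of [ADH2].

First, rescaling ℍ²_c to ℍ²₁ gives

$$R+c^2T\ge c\mu_1\ge c\mu. \tag{11}$$

Second, use the enclosed area A as the radial variable. A circle enclosing area A has squared length 4πA+c²A². Hence

$$6\int|\nabla_{\mathbb H}u|^2=R_0+6c^2\int A^2u_A^2,\qquad R_0:=6\int4\pi A\,u_A^2 .$$

Hardy's inequality ∫A²u_A² ≥ ¼∫u², together with ∫u² ≤ T/2, gives

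$$R\ge R_0-\tfrac14c^2T. \tag{12}$$

Now regard u as a function on S²×ℝ² through the same variable A. Theorem 1, applied to its dilates, gives αR₀+βT ≥ √(αβ) μ for all α,β ≥ 0. Weighting (12) by s ∈ [0,1] and (11) by 1−s, we obtain

$$R+T\ge\mu\Big[(1-s)c+\sqrt{s(1-c^2)+\tfrac34s^2c^2}\Big].$$

If c² ≤ 2/5, take s = 1. The bracket is then at least √(9/10) > 2√2/3.

If c² ≥ 2/5, take s = 2(1−c²)/(3c²). The bracket then equals (2c+1/c)/3 ≥ 2√2/3.

Thus Λ₄,₁ ≥ (2√2/3)μ ≥ (2√2/3)·18π = 12√2π. ∎

### Proof of Corollary 4

Suppose the presentation has j generators. Start from ℂP² # j(S¹×S³), whose Yamabe invariant is 12√2π [GL, Theorem A]. Perform surgery on k disjoint circles representing the relators. The resulting manifold X has fundamental group Γ, and σ(X) ≥ 12√2π by Corollary 3.

We have χ(X) = 3−2j+2k. The rank hypothesis gives b₁(X) = j−k, and so b₂(X) = 1. Orient X so that its intersection form is positive definite.

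Gursky and LeBrun [GL, §5] proved that σ(X) ≤ 4π√(2b₂(X)+16) whenever the intersection form is nontrivial and positive definite. Here this bound equals 12√2π. ∎

## 5. Proof of Theorem 5

Put N = m+n, p = 2N/(N−2) and q = 2m/(m−2). For a metric g on an m-manifold and a compactly supported f ≠ 0, define

$$J_g(f)=\Big(\int a_N|\nabla f|^2+s_gf^2\Big)\,\|f\|_2^{2n/m}\,\|f\|_p^{-2N/m}.$$

This is unchanged when g is multiplied by a constant.

Let g be a Yamabe metric of positive scalar curvature on a closed manifold M. Testing with products f·ψ(z) and optimizing over ψ gives

$$Y(M\times\mathbb R^n)\le C_{m,n}\,J_g(f)^{m/N}.$$

For f = 1 the right side equals Y_{ℝⁿ}(M×ℝⁿ), and J_g(1) = Y(M,g). So it suffices to find a Yamabe metric g on Sᵐ and a function f with J_g(f) < Y(g). The gain will come from a_N < a_m.

**Step 1: a scalar-flat model.** The sphere Sᵐ carries metrics of negative scalar curvature [Au]. Follow a smooth path from the round metric toward one of them, and stop when the first eigenvalue of the conformal Laplacian first vanishes. After reparametrization and a fixed conformal change, we obtain metrics h_t, t ≥ 0, with two properties:

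- h₀ is scalar-flat and has volume one.
- For t > 0, the first eigenvalue λ_t of L_t = −a_mΔ+s_{h_t} is positive.

As t → 0, we have λ_t → 0, the positive L²-normalized eigenfunction φ_t tends uniformly to 1, and the second eigenvalue stays bounded away from zero.

It follows that Y(h_t)/λ_t → 1. For the upper bound, test with φ_t. For the lower bound, write a test function as αφ_t+ψ with ψ ⊥ φ_t. Its energy is at least λ_tα²+κ‖ψ‖_q², with κ > 0 independent of t.

Fix a point o, and let d be the distance to o. Let U_t be λ_t times the Green function of L_t with pole o. By the uniform spectral gap,

$$U_t=\phi_t(o)\phi_t+O(\lambda_td^{2-m})$$

uniformly in small t. The metric k_t = U_t^{4/(m−2)}h_t is scalar-flat on Sᵐ∖{o}.

Fix a small η > 0 and define δ by δ^{m−2} = ηλ_t. Let χ be a standard cutoff that vanishes for d ≤ δ and equals 1 for d ≥ 2δ. Put f_t = χφ_t/U_t. By conformal covariance,

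$$a_m\int|\nabla f_t|^2_{k_t}\,dv_{k_t}=\lambda_t\int\chi^2\phi_t^2+a_m\int\phi_t^2|\nabla\chi|^2\le(1+C\eta)\lambda_t .$$

On the support of χ we have U_t ≤ C/η, and U_t → 1 pointwise away from o. So for b ∈ {2,p}, dominated convergence gives

$$\int f_t^b\,dv_{k_t}=\int(\chi\phi_t)^bU_t^{\,q-b}\,dv_{h_t}\to1 .$$

Therefore

$$\limsup_{t\to0}\frac{J_{k_t}(f_t)}{Y(h_t)}\le\frac{a_N}{a_m}(1+C\eta),$$

which is less than 1 for small η. Fix a small t, and write h, k, f for h_t, k_t, f_t. Then 0 < J_k(f) < Y(h). Since Y is continuous along the path and vanishes at h₀, there is a metric h′ on Sᵐ with

$$J_k(f)<Y(h')<Y(h).$$

**Step 2: gluing.** We use Kobayashi's connected sum construction [Ko, proof of Theorem 2]. It gives conformal classes on Sᵐ#Sᵐ = Sᵐ that agree with [h] and [h′] outside shrinking balls about o and about a point of the second summand. Their Yamabe constants s_j tend to min{Y(h),Y(h′)} = Y(h′).

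Let g_j be unit-volume Yamabe metrics in these classes. On the first summand, write g_j = u_j^{4/(m−2)}h. Take ξ ∈ C_c^∞(Sᵐ∖{o}). For large j, testing the Yamabe equation with ξ²u_j and using Hölder's inequality gives

$$(Y(h)-s_j)\,\|\xi u_j\|_q^2\le a_m\|\nabla\xi\|_m^2 .$$

A logarithmic cutoff can be chosen equal to 1 on any given compact subset of Sᵐ∖{o}, with ‖∇ξ‖_m arbitrarily small. Hence u_j → 0 in L^q_loc(Sᵐ∖{o}). By ε-regularity, the convergence is locally uniform.

Fix x₀ ≠ o. By Harnack's inequality and elliptic estimates, a subsequence of u_j/u_j(x₀) converges in C²_loc to a positive solution of (−a_mΔ+s_h)U = 0 on Sᵐ∖{o}. By Bôcher's theorem, U is a multiple of the Green function.

So constant multiples of g_j converge to k in C² on the support of f. Consequently

$$J_{g_j}(f)\to J_k(f)<Y(h')=\lim_j Y(g_j).$$

For large j in the subsequence, g_j is the required metric. ∎
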